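# The strong conciseness conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a pro-2 group whose set of fourth powers is countably infinite. This disproves the Strong Conciseness Conjecture of Detomi, Klopsch and Shumyatsky, and both of the weaker conjectures proposed with it. We also construct counterexamples for every word $u^n$ with $u\ne1$ and $n$ not squarefree. These can be taken finitely generated when $u$ is a commutator word. We prove that the $n$-Engel word is strongly concise if and only if $n\le 2$. The same constructions disprove the Lévai–Pyber conjecture and answer Dixon's question on gaps in word probabilities negatively.

## 1. Introduction

For a word $w$ and a profinite group $G$, let $G_w$ be the set of values of $w$ in $G$, and let $w(G)$ be the closed subgroup they generate. The word $w$ is *strongly concise* if $w(G)$ is finite for every profinite group $G$ with $|G_w|<2^{\aleph_0}$. The central conjecture of the subject is due to Detomi, Klopsch and Shumyatsky [7].

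> **Strong Conciseness Conjecture.** Every word is strongly concise.

The version with $|G_w|\le\aleph_0$ was conjectured earlier by Detomi, Morigi and Shumyatsky [8]. Two weaker conjectures [7, Conjectures 1.5 and 1.6] assert that if $|G_w|<2^{\aleph_0}$, then

* **(W1)** $w(G)$ is generated by finitely many $w$-values;
* **(W2)** some open subgroup of $G$ satisfies the law $w=1$.

### Previous results

All previous results known to me are positive.

* Multilinear commutator words are strongly concise, as are $x^2$, $x^3$, $x^6$ and $[x,y,y]$ [7].
* Every word is strongly concise in nilpotent [7], virtually nilpotent [6] and linear [12] profinite groups.
* The Engel words $[x,{}_ny]$ are strongly concise in finitely generated profinite groups [13].
* If $|G_w|<2^{\aleph_0}$, then $w(w(G))$ is finite [17].
* De las Heras, Pintonello and Shumyatsky [11] proved the analogue of the conjecture for the coprime commutators $\gamma_k^*$ and $\delta_k^*$. Their paper was the starting point of this one.

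### New results

The conjecture fails for the first power word left open in [7].

**Theorem A.** *There is a centre-by-metabelian pro-2 group of exponent 8 whose set of fourth powers is $\{1,z_1,z_2,\dots\}$, where the $z_i$ are independent central involutions. Every open subgroup of this group has exponent 8.*

Call a pro-$p$ group $G$ a *witness* for $w$ if

1. $G_w$ is countable;
2. $w(G)$ is elementary abelian;
3. no open subgroup of $G$ satisfies the law $w=1$.

In a witness, $G_w$ is infinite, since otherwise some open subgroup would avoid all the nontrivial values. So $|G_w|=\aleph_0$, and $w(G)$ is not finitely generated. A witness therefore refutes the conjecture of [8], the Strong Conciseness Conjecture, (W1) and (W2) for $w$.

**Theorem B.** *Let $u$ be a nontrivial element of the free group $F$ of rank $d$. Let $p$ be a prime and $n$ a positive multiple of $p^2$.*

1. *The word $u^n$ has a witness that is a soluble pro-$p$ group of finite exponent.*
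2. *If $u\in[F,F]$, then $u^n$ has a witness that is a $(d+1)$-generator soluble pro-$p$ group.*

For example, $[x,y]^4$ takes exactly $\aleph_0$ values in some 3-generator pro-2 group. The hypothesis in part 2 is necessary. If $u\notin[F,F]$, a profinite group with fewer than $2^{\aleph_0}$ values of $u^n$ is periodic [7, Lemma 2.4], and hence locally finite [19].

**Theorem C.** *For every $n\ge3$, the word $[x,{}_ny]$ has a witness that is a soluble pro-2 group of finite exponent. Hence $[x,{}_ny]$ is strongly concise if and only if $n\le2$.*

The positive cases $n\le 2$ are those of [7]. Theorem C shows that finite generation cannot be dropped from the theorem of Khukhro and Shumyatsky [13] for any $n\geq 3$.

Our groups also settle two probabilistic problems. For a finite group $X$, let $\Pr(X,w)$ be the proportion of tuples on which $w=1$.

* Say that $w$ has a *gap* if there is $\delta>0$ such that $\Pr(X,w)>1-\delta$ forces $w(X)=1$, for all finite $X$. Dixon [9] asked whether every word has a gap; see also [2, Question 13.1] for power words. Gaps are known for $[x,y]$ [10], and for the 2-Engel and metabelian words [5].
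* Lévai and Pyber [16] conjectured that if the solutions of $x^n=1$ in a profinite group have positive Haar measure, then they contain a coset of an open subgroup. This is Problem 14.53 of the Kourovka Notebook. It is known for $n=2$ [16] and $n=3$ [1].

**Theorem D.** *Let $w$ be any word as in Theorem B or C, with $p=2$ in the latter case, and let $\delta>0$.*

1. *There is a finite $p$-group $X$ with $1-\delta<\Pr(X,w)<1$.*
2. *There is a pro-$p$ group in which the solution set of $w=1$ has Haar measure greater than $1-\delta$ and has empty interior.*

*In particular, the Lévai–Pyber conjecture fails for every $n$ that is not squarefree, and $[x,{}_ny]$ has a gap if and only if $n\le2$.*

The method is to build finite groups in which a word is nontrivial only above a small prescribed subset of a large quotient. We then combine infinitely many of them so that the subsets are disjoint, or nearly so. The 2-groups of Section 2 are of the kind used by Vaughan-Lee [18], Bryant [4] and Kleiman [14] for the finite basis problem. The idea of making a word compute a prescribed function was suggested by Kleiman's work on varieties [15]. No result of those papers is needed.

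**Conventions.** Actions are on the right, $[x,y]=x^{-1}y^{-1}xy$, and commutators are left-normed. Subgroups of profinite groups are closed, and generation is topological.

## 2. Fourth powers

Let $D$ be a finite abelian 2-group and $M=\mathbb F_2[D]$. Let $\varepsilon:M\to\mathbb F_2$ be the augmentation, and let $\theta\mapsto\theta^*$ be the linear extension of $g\mapsto g^{-1}$. Let $R$ be a finite $\mathbb F_2[D]$-module and $\omega:M\times M\to R$ an alternating, $D$-equivariant bilinear map.

Let $H(\omega)$ be generated by a central copy of $R$ and elements $e_g$, for $g\in D$, subject to
$$e_g^2=1,\qquad [e_g,e_{g'}]=\omega(g,g').$$
This is a central extension of $M$ by $R$. For a concrete model, order $D$ and let $\beta$ be the bilinear map with $\beta(g,g')=\omega(g,g')$ for $g>g'$ and $\beta(g,g')=0$ otherwise. Give $M\times R$ the product
$$(m,r)(m',r')=(m+m',\,r+r'+\beta(m,m')).$$

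The presentation shows that $D$ acts on $H(\omega)$, by $(e_g)^{g'}=e_{gg'}$ and by the given action on $R$. Commutation in $H(\omega)$ induces $\omega$. Squaring induces an equivariant map $Q:M\to R$ with
$$Q(m+m')=Q(m)+Q(m')+\omega(m,m').$$
We also write $\varepsilon$ for the composite $H(\omega)\to M\to\mathbb F_2$.

**Lemma 2.1.** *Suppose $R=\mathbb F_2$, and let $m\in M$.*

1. *If $\theta=\theta^*\in M$, then $\omega(m,m\theta)=\varepsilon(m)\,\omega(1,\theta)$.*
2. *If $b\in D$ and $b^2=1$, then $Q(m+mb)=\varepsilon(m)\,\omega(1,b)$.*

*Proof.* The form $\omega$ is symmetric and $D$-invariant, so
$$\omega(m',m\theta)=\omega(m'\theta^*,m)=\omega(m,m'\theta).$$
The cross terms therefore cancel, and $m\mapsto\omega(m,m\theta)$ is additive. Its value on every $g\in D$ is $\omega(1,\theta)$. This proves (1). Since $Q(mb)=Q(m)$, we have $Q(m+mb)=\omega(m,mb)$, and (2) follows. ∎

Now let $D$ be elementary abelian, and let $f:D\to\mathbb F_2$ be **any** function with $f(1)=0$. Take $R=\mathbb F_2$ and $\omega(g,g')=f(gg')$. Write $H_f=H(\omega)$, and let $z$ be the nontrivial element of $R$.

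If $a\in D$ and $h\in H_f$ has image $m$, then $(ah)^2=h^ah$ has image $ma+m$. By Lemma 2.1(2), in $D\ltimes H_f$ we have
$$(ah)^4=z^{\varepsilon(h)f(a)}. \tag{2.1}$$

**Proof of Theorem A.** Let $A=\prod_{i\ge1}\langle c_i\rangle$ be a Cartesian product of groups of order 2. Let $A\to A_i=\langle c_1,\dots,c_i\rangle$ be the projection. The *level* of $1\neq a\in A$ is the position of its first nontrivial coordinate. Thus $a$ maps to $c_i\in A_i$ if and only if $a$ has level $i$.

Let $f_i:A_i\to\mathbb F_2$ be the indicator function of $\{c_i\}$. Put $H_i=H_{f_i}$, with central involution $z_i$. Let $A$ act on $H_i$ through $A_i$, and set
$$G=A\ltimes\prod_{i\ge1}H_i .$$
This is a pro-2 group. The subgroup $\prod\langle z_i\rangle$ is central, with metabelian quotient. For $a\in A$ and $h=(h_i)$, formula (2.1) gives
$$(ah)^4=\begin{cases}z_i^{\varepsilon(h_i)}&\text{if $a$ has level $i$},\\ 1&\text{if }a=1.\end{cases}$$
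So the fourth powers are exactly $1,z_1,z_2,\dots$.

Choose $k_i\in H_i$ with $\varepsilon(k_i)=1$. The elements $c_ik_i$ have order 8 and converge to 1, so every open subgroup contains one of them. ∎

In fact the set of fourth powers can be prescribed almost arbitrarily.

**Proposition 2.2.** *Let $S$ be a closed subset of $Z=\mathbb F_2^{\mathbb N}$ containing $0$. There is a pro-2 group with central subgroup $Z$ whose set of fourth powers is $S$.*

*Proof.* A nonempty closed subset of a Cantor set is a retract of it. So there is a continuous surjection $f=(f_i):A\to S$ with $f(1)=0$. Each coordinate $f_i$ factors through a finite quotient of $A$; form $H_{f_i}$ using that quotient. Let $K\le\prod H_{f_i}$ consist of the elements $h=(h_i)$ for which all $\varepsilon(h_i)$ have a common value $\varepsilon(h)$. In $A\ltimes K$, formula (2.1) reads $(ah)^4=\varepsilon(h)f(a)\in Z$. ∎

## 3. Prime powers

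Fix a prime $p$ and a power $q$ of $p$ with $q\ge p^2$. Put $r=q/p$. We prove an analogue of (2.1) for $q$-th powers.

**Lemma 3.1.** *There exist a finite $p$-group $N$, an automorphism $\sigma$ of order $p$, a $\sigma$-invariant central subgroup $Z$, an element $1\ne z\in Z$, and a $\sigma$-invariant epimorphism $\varepsilon:N\to\mathbb F_p$ vanishing on $Z$, such that:*

1. *$g^r\in Z$ for all $g\in N$;*
2. *$y\,y^{\rho}\cdots y^{\rho^{p-1}}=1$ for all $y\in Z$ and $\rho\in\langle\sigma\rangle$; in particular $Z^p=1$;*
3. *$(\rho g)^q=z^{\varepsilon(g)}$ in $\langle\sigma\rangle\ltimes N$, for all $g\in N$ and $1\ne\rho\in\langle\sigma\rangle$.*

*Proof.* Let $\Lambda$ be the ring of $p\times p$ matrices over $\mathbb F_p[[t]]$ that are upper triangular modulo $t$. Put
$$\Pi=E_{12}+E_{23}+\dots+E_{p-1,p}+tE_{p1},\qquad J=\Lambda\Pi=\Pi\Lambda .$$
Then $\Pi^p=t$. Every element of $\Lambda$ is uniquely of the form $\sum_{i\ge0}d_i\Pi^i$, with each $d_i$ diagonal over $\mathbb F_p$. Conjugation by $\Pi$ is an automorphism $\sigma$ of order $p$. It preserves determinants and cyclically permutes the entries of each $d_i$.

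Let $U_i=\{g\in1+J^i:\det g=1\}$, and define
$$N=U_1/U_{r+1},\qquad Z=U_r/U_{r+1},\qquad \varepsilon(1+d_1\Pi+\cdots)=\operatorname{tr}d_1 .$$
We regard $N$ as a group of units of $\Lambda/J^{r+1}$. The subgroup $Z$ is central. The map $\varepsilon$ is a $\sigma$-invariant homomorphism, and it vanishes on $Z$ because $r\ge2$. It is onto because $1+E_{12}=1+E_{11}\Pi\in U_1$. This element also shows that $\sigma$ is nontrivial on $N$.

(1) For $x\in J$ we have $(1+x)^r=1+x^r\in1+J^r$.

(2) Put $e=r/p$. This is a positive integer because $p^2\mid q$, and $\Pi^r=t^e$. Write $y\in U_r$ as $y=1+t^e(d+x)$, with $d$ diagonal over $\mathbb F_p$ and $x\in J$. Then
$$1=\det y\equiv1+t^e\operatorname{tr}d\pmod{t^{e+1}},$$
so $\operatorname{tr}d=0$. Modulo $J^{r+1}$, the product in (2) equals $1+t^e\sum_{i=0}^{p-1}d^{\rho^i}$. The sum is $pd=0$ if $\rho=1$, and it is the scalar matrix $\operatorname{tr}d=0$ otherwise.

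(3) For $\rho\neq1$ we have
$$(\rho g)^p=g^{\rho^{p-1}}\cdots g^\rho g\equiv1+\varepsilon(g)\Pi\pmod{J^2}.$$
Taking $r$-th powers gives $(\rho g)^q\equiv1+\varepsilon(g)\Pi^r\pmod{J^{r+1}}$. Choosing $\varepsilon(g)=1$ shows that $z=1+\Pi^r$ lies in $Z$, and (3) follows. ∎

**Proposition 3.2.** *Let $A$ be a finite elementary abelian $p$-group and $C\le A$ a subgroup of order $p$. There exist a finite $p$-group $H$ with an action of $A$, an $A$-invariant epimorphism $\varepsilon:H\to\mathbb F_p$, and $z\in H$ of order $p$, such that in $A\ltimes H$*
$$(ah)^q=\begin{cases}z^{\varepsilon(h)}&\text{if }a\in C\setminus\{1\},\\ 1&\text{otherwise.}\end{cases}\tag{3.1}$$
*The exponent of $H$ divides $q$, and its nilpotency class is bounded in terms of $q$.*

*Proof.* Take $N,\sigma,Z,z,\varepsilon$ from Lemma 3.1. Write $A=C\times B$ and identify $C$ with $\langle\sigma\rangle$. Let $A$ act on the group $N^B$ of functions $B\to N$ by
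$$h^{\rho b}(x)=h(bx)^\rho\qquad(\rho\in C,\ b,x\in B).$$
The subgroup $Y=\{y\in Z^B:\prod_xy(x)=1\}$ is central in $N^B$ and $A$-invariant. Put $H=N^B/Y$ and $\varepsilon(h)=\sum_x\varepsilon(h(x))$. Identify $Z^B/Y$ with $Z$ by multiplying coordinates.

Let $a=\rho b$ and $h\in N^B$, and compute $y=(ah)^q$ in $A\ltimes N^B$. Since $(ah)^p\in N^B$, Lemma 3.1(1) gives $y\in Z^B$. Hence $y$ commutes with $h$. It also commutes with $ah$, so $y^a=y$. This means that
$$y(b^ix)=y(x)^{\rho^{-i}}\quad\text{for all }i\text{ and }x.$$

If $b\ne1$, Lemma 3.1(2) shows that the product of $y$ over each coset of $\langle b\rangle$ is trivial. So $y\in Y$.

If $b=1$, then $y(x)=(\rho h(x))^q$. This equals $z^{\varepsilon(h(x))}$ for $\rho\ne1$, and equals 1 for $\rho=1$. Multiplying over $x$ gives (3.1).

The last assertion holds because $H$ is a quotient of a direct power of $N$. ∎

## 4. Powers of arbitrary words

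Let $w=u^n$ be as in Theorem B, and let $q$ be the largest power of $p$ dividing $n$.

**Proposition 4.1.** *Let $\Gamma$ be a countably based pro-$p$ group. Suppose that all $u$-values of $\Gamma$ lie in an elementary abelian normal subgroup $A$, and that no open subgroup of $\Gamma$ satisfies $u=1$.*

*Then $w$ has a witness $G=\Gamma\ltimes M$, with $M$ nilpotent of exponent dividing $q$. If $\Gamma$ is finitely generated, there is $\psi\in M$ such that $G_0=\langle\Gamma,\psi\rangle$ is also a witness.*

*Proof.* **Step 1: the construction.** The group $A$ is infinite, since otherwise an open subgroup meeting $A$ trivially would satisfy $u=1$. Take a descending chain of open normal subgroups of $\Gamma$ with successive indices $p$ and trivial intersection. Passing to a subsequence, we obtain $\Gamma=\Gamma_0>\Gamma_1>\cdots$ with
$$|A\cap\Gamma_{i-1}:A\cap\Gamma_i|=p\quad\text{for all }i\ge1.$$

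Put $P_i=\Gamma/\Gamma_i$. Let $A_i$ and $C_i$ be the images in $P_i$ of $A$ and $A\cap\Gamma_{i-1}$, and put $T_i=P_i/A_i$. Then $C_i$ is normal in $P_i$ and has order $p$. Say that $a\in A$ has *level* $i$ if $a\in\Gamma_{i-1}\setminus\Gamma_i$. Equivalently, the image of $a$ in $P_i$ lies in $C_i\setminus\{1\}$. Every nontrivial element of $A$ has exactly one level.

Apply Proposition 3.2 to $(A_i,C_i)$ to get $H_i,\varepsilon_i,z_i$. Define
$$M_i=\{\phi:P_i\to H_i\ \mid\ \phi(ga)=\phi(g)^a\text{ for all }g\in P_i,\ a\in A_i\}.$$
Under pointwise multiplication, $M_i\cong H_i^{|T_i|}$. The group $P_i$, and hence $\Gamma$, acts on $M_i$ by $\phi^\gamma(g)=\phi(\gamma g)$. Put
$$M=\prod_{i\ge1}M_i,\qquad G=\Gamma\ltimes M.$$
Then $G$ is a pro-$p$ group, and $M$ is nilpotent of exponent dividing $q$.

**Step 2: there are only countably many values.** Every $u$-value in $G$ has the form $a\phi$, with $a\in A$ and $\phi=(\phi_i)\in M$. Let $\bar a$ be the image of $a$ in $A_i$. For $g\in P_i$ we have $\phi_i^{\,a}(g)=\phi_i(g)^{\bar a^g}$. Hence $a\phi\mapsto\bar a^g\phi_i(g)$ is a homomorphism $A\ltimes M\to A_i\ltimes H_i$.

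The element $(a\phi)^q$ lies in $M$. By (3.1) and the normality of $C_i$, its $i$-th component is the function
$$g\longmapsto\begin{cases}z_i^{\varepsilon_i(\phi_i(g))}&\text{if $a$ has level $i$},\\1&\text{otherwise.}\end{cases}\tag{4.1}$$
At most one component is nontrivial. So $G_w\subseteq\bigcup_iM_i$, which is countable. Formula (4.1) also shows that $w(G)$ is elementary abelian. Both properties pass to subgroups of $G$.

**Step 3: producing nontrivial values.** Let $V_i$ be the regular module of functions $T_i\to\mathbb F_p$. Since $\varepsilon_i$ is $A_i$-invariant, there is a homomorphism
$$\pi_i:G\to T_i\ltimes V_i,\qquad \gamma\phi\mapsto\bar\gamma\cdot(\varepsilon_i\circ\phi_i),$$
where $\bar\gamma$ is the image of $\gamma$ in $T_i$. It maps $M_i$ onto $V_i$. Because $n/q$ is prime to $p$, formula (4.1) shows that
$$(a\phi)^n\ne1\quad\text{whenever $a$ has level $i$ and }\pi_i(\phi)\ne0. \tag{4.2}$$

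Suppose that $\gamma_1,\dots,\gamma_d\in\Gamma$ and that $a=u(\gamma_1,\dots,\gamma_d)$ has level $i$. Collecting terms in $T_i\ltimes V_i$ gives
$$u(\bar\gamma_1v_1,\dots,\bar\gamma_dv_d)=v_1\theta_1+\dots+v_d\theta_d\qquad(v_1,\dots,v_d\in V_i),$$
for fixed elements $\theta_s$ of the group algebra $\mathbb F_p[\langle\bar\gamma_1,\dots,\bar\gamma_d\rangle]$.

We claim that some $\theta_s$ is nonzero. By the Kaloujnine–Krasner theorem, $P_i$ embeds in the regular wreath product $T_i\ltimes A_i^{T_i}$, compatibly with the projections to $T_i$. The image of $a$ is a nontrivial element of the base group. Applying a suitable linear functional $A_i\to\mathbb F_p$ in every coordinate gives a homomorphism $P_i\to T_i\ltimes V_i$ that does not kill $a$. It sends each $\gamma_s$ to some $\bar\gamma_sv_s$, and the claim follows.

Fix $s$ with $\theta_s\ne0$. By (4.2), for $\phi\in M$,
$$\pi_i(\phi)\theta_s\ne0\quad\Longrightarrow\quad 1\neq w(\gamma_1,\dots,\gamma_s\phi,\dots,\gamma_d)\in M_i. \tag{4.3}$$

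**Step 4: $G$ is a witness.** Let $O$ be an open subgroup of $G$. For some $j$, it contains $\Gamma_j$ and all $M_i$ with $i>j$. By hypothesis there are $\gamma_1,\dots,\gamma_d\in\Gamma_j$ on which $u$ is nontrivial. This value has some level $i>j$. Since $\pi_i(M_i)=V_i$, statement (4.3) gives a nontrivial $w$-value with all its arguments in $O$.

**Step 5: finite generation.** Suppose that $\Gamma$ is finitely generated. The infinite elementary abelian group $A$ is not finitely generated, so it is not open in $\Gamma$. Hence $|T_j|\to\infty$.

Choose $\psi=(\psi_i)\in M$ such that each $\varepsilon_i\circ\psi_i$ is the indicator function of $1\in T_i$. Put $G_0=\langle\Gamma,\psi\rangle$. The $\Gamma$-conjugates of $\psi$ show that $\pi_i(G_0\cap M)=V_i$ for every $i$.

Let $O$ be an open subgroup of $G_0$, of index $p^c$. Choose $j$ with $\Gamma_j\le O$ and $|T_j|>c$. Choose $\gamma_1,\dots,\gamma_d\in\Gamma_j$ on which $u$ takes a nontrivial value, of level $i>j$, and let $\theta_s\ne0$ be as in Step 3.

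Let $S$ be the image of $\Gamma_j$ in $T_i$. Then $\theta_s\in\mathbb F_p[S]$, and $V_i$ is a free $\mathbb F_p[S]$-module of rank $|T_i:S|=|T_j|$. So multiplication by $\theta_s$ on $V_i$ has rank at least $|T_j|>c$. The subspace $\pi_i(O\cap M)$ has codimension at most $c$, so $\theta_s$ does not annihilate it. By (4.3), $O$ does not satisfy $w=1$. ∎

**Proof of Theorem B(1).** Free groups are residually finite $p$-groups. So there is a finite $p$-group $P$ of least order in which $u$ is not a law. Let $C$ be a central subgroup of order $p$. By minimality, $u(P)=C$.

Take $\Gamma=P^{\mathbb N}$ and $A=C^{\mathbb N}$. Every open subgroup of $\Gamma$ contains a copy of $P$, so Proposition 4.1 applies. The resulting witness is soluble and has finite exponent. ∎

**Proof of Theorem B(2).** Let $\widehat F$ be the free pro-$p$ group on $x_1,\dots,x_d$; it contains $F$. Put
$$K_0=[\widehat F,\widehat F],\qquad K_{j+1}=K_j^p[K_j,K_j].$$
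These subgroups are invariant under all continuous endomorphisms, and their intersection is trivial. Choose $j$ with $u\in K_j\setminus K_{j+1}$.

The group $\Gamma=\widehat F/K_{j+1}$ is soluble and $d$-generated. Its $u$-values lie in the elementary abelian normal subgroup $A=K_j/K_{j+1}$. By Proposition 4.1, it remains to show that no open subgroup of $\Gamma$ satisfies $u=1$. For this it suffices to prove that
$$u(x_1^{p^m},\dots,x_d^{p^m})\notin K_{j+1}\quad\text{for all }m.\tag{4.4}$$

Identify $\widehat F/K_0$ with $\mathbb Z_p^d$, and let $W$ be the preimage of $p^m\mathbb Z_p^d$. As an open subgroup of a free pro-$p$ group, $W$ is free pro-$p$. Hence the map $W\to p^m\mathbb Z_p^d\to\mathbb Z_p^d$, whose second arrow is division by $p^m$, lifts to a continuous homomorphism $\lambda:W\to\widehat F$.

We have $\lambda(K_0)\le K_0$, so $\lambda(K_{j+1})\le K_{j+1}$ by induction. The elements $y_s=\lambda(x_s^{p^m})$ satisfy $y_s\equiv x_s\pmod{K_0}$. Thus $x_s\mapsto y_s$ defines an automorphism of $\widehat F$, and
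$$\lambda\big(u(x_1^{p^m},\dots,x_d^{p^m})\big)=u(y_1,\dots,y_d)\notin K_{j+1}.$$
This proves (4.4). ∎

## 5. Engel words

Let $n\ge3$. Write $n=q+j$, where $q\ge2$ is a power of 2 and $1\le j\le q$. Let $T=\langle\tau\rangle$ be cyclic of order $q$, and put
$$R=\mathbb F_2[T]/\big((1+\tau)^j\big),\qquad I=(1+\tau)R.$$
The ring $R$ is local, with $R/I=\mathbb F_2$, $I^j=0$ and $(1+\tau)^{j-1}\ne0$.

Let $A$ be a finite elementary abelian 2-group and $1\ne c\in A$. Put $D=A\times T$ and $M=\mathbb F_2[D]$. For $g\in D$, let $\tilde g$ be its image under $D\to T\to R$. Let $g$ act on $R$ as multiplication by $\tilde g$. Define
$$\omega(g,g')=\begin{cases}\tilde g&\text{if }g'=gc,\\0&\text{otherwise.}\end{cases}$$
This extends to an alternating, equivariant bilinear map $M\times M\to R$. As in Section 2, form $H=H(\omega)$, and put $E=E(A,c)=D\ltimes H$.

**Proposition 5.1.** *Let $x,y\in E$ have images $a',a$ under the projection $E\to A$. Then $[x,{}_ny]\in R$, and this element is trivial unless $c\in\{a,a',aa'\}$. It is nontrivial for $x=c$ and $y=\tau e_1$.*

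*Proof.* Write $x=g'h'$ and $y=gh$, with $g,g'\in D$ and $h,h'\in H$. Let $m,m'\in M$ be the images of $h,h'$. The element $k=[x,y]$ lies in $H$ and has image
$$\mu=m'(1+g)+m(1+g'),\qquad\text{so that }\varepsilon(\mu)=0.$$
Commutation with $y$ acts on both $M$ and $R$ as multiplication by $1+g$. Since $(1+g)^q=1+g^q=0$, the element $\xi=[k,{}_qy]$ lies in $R$. Moreover,
$$[x,{}_ny]=\xi\,(1+\tilde g)^{j-1}.\tag{5.1}$$
As $1+\tilde g\in I$, this is trivial whenever $\xi\in I$.

Suppose first that $q\ge4$ and that the $T$-component of $g$ does not generate $T$. Then $g^{q/2}=1$, so $(1+g)^{q/2}$ annihilates both $M$ and $R$. Thus $[k,{}_{q/2}y]\in R$, and $\xi$ is trivial.

In all remaining cases, $g'^2\in\langle g\rangle$. Indeed, either $q=2$ and $g'^2=1$, or $\langle g^2\rangle=\langle\tau^2\rangle$ contains all squares of $D$.

We compute $\xi$ modulo $I$, working in $E/I=D\ltimes H(\bar\omega)$. Here $\bar\omega$ is the reduction of $\omega$, and $\bar Q$ will denote the corresponding squaring map. The subgroup $R/I=\mathbb F_2$ is central in $E/I$, and Lemma 2.1 applies. For $\theta\in M$, the value $\bar\omega(1,\theta)$ is the coefficient $\theta_c$ of $c$ in $\theta$.

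In every group, $[l,y,y]=[l,y]^{-2}[l,y^2]$. Apply this to $l=[k,{}_{2s-2}y]$. This element has the same image in $M$ as $[k,{}_{s-1}y^2]$, so the two differ by a central factor. We obtain, modulo $I$,
$$[k,{}_{2s}y]=[k,{}_sy^2]\cdot\bar Q\big(\mu(1+g)^{2s-1}\big).$$
Using this successively for $y,y^2,\dots,y^{q/2}$ gives
$$\xi\equiv[k,y^q]\prod_{1\le 2^i\le q/2}\bar Q\big(\mu(1+g)^{q-2^i}\big)\pmod I.$$

Put $b=g^{q/2}$, so that $b^2=1$ and $(1+g)^{q/2}=1+b$. Each argument of $\bar Q$ in the product has the form $\mu'(1+b)$, where $\mu'$ is a multiple of $\mu$. Then $\varepsilon(\mu')=0$, so each of these factors is trivial by Lemma 2.1(2).

The element $y^q\in H$ has image $m\nu$, where $\nu=1+g+\dots+g^{q-1}$. By invariance of $\bar\omega$ and the identity $(1+g^{-1})\nu=0$,
$$\xi+I=\bar\omega(\mu,m\nu)=\bar\omega(m,m\theta),\qquad\text{where }\theta=(1+g'^{-1})\nu .$$
Since $\nu^*=\nu$ and $g'^2\nu=\nu$, we have $\theta^*=\theta$. Lemma 2.1(1) now gives
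$$\xi+I=\varepsilon(m)\,\theta_c.\tag{5.2}$$

The support of $\theta$ lies in $\langle g,g'\rangle$. So if $\xi\notin I$, then $c\in\langle g,g'\rangle$, and projecting to $A$ gives $c\in\{a,a',aa'\}$. With (5.1), this proves the first assertion.

For $x=c$ and $y=\tau e_1$, we have $m=1$ and $\theta=(1+c)(1+\tau+\dots+\tau^{q-1})$. So $\theta_c=1$, and $\xi$ is a unit of $R$ by (5.2). By (5.1), the value is $\xi(1+\tau)^{j-1}\ne0$. ∎

**Proof of Theorem C.** Take $A=\prod_{i\ge1}\langle c_i\rangle$, its quotients $A_i$, and the notion of level from the proof of Theorem A. Write $E_i=E(A_i,c_i)=A_i\ltimes L_i$, where $L_i=T\ltimes H_i$. Let $R_i\le H_i$ be the copy of $R$. Put
$$G=A\ltimes\prod_{i\ge1}L_i.$$
This is a soluble pro-2 group of finite exponent.

Let $x,y\in G$ have images $a',a\in A$. By Proposition 5.1, $[x,{}_ny]$ lies in the elementary abelian group $\prod R_i$. Its $i$-th component is trivial unless one of $a,a',aa'$ has level $i$. So at most three components are nontrivial, and there are only countably many values.

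Every open subgroup of $G$ contains $c_i$ and $L_i$ for large $i$. By the last assertion of Proposition 5.1, it is not an $n$-Engel group. Thus $G$ is a witness. ∎

## 6. Proof of Theorem D

(1) Let $w=[x,{}_ny]$. By Proposition 5.1, $w$ is not a law in $E_i$. For a uniformly random pair in $E_i$, each of $a,a',aa'$ is uniformly distributed in $A_i$. Hence
$$1-3\cdot2^{-i}\le\Pr(E_i,w)<1.$$

Now let $w=u^n$. Use $\Gamma=P^{\mathbb N}$ as in the proof of Theorem B(1), taking $\Gamma_i$ to be the kernel of the projection onto the first $i$ factors. Consider the finite quotient $X_i=P^i\ltimes M_i$ of $G$.

There are $u$-values of level $i$, so $w$ is not a law in $X_i$, by (4.3). By (4.1), a tuple in $X_i$ can have nontrivial $w$-value only if $u$ vanishes on its projection to each of the first $i-1$ copies of $P$. Therefore
$$1-\Pr(P,u)^{i-1}\le\Pr(X_i,w)<1.$$
Since $\Pr(P,u)<1$, the lower bound tends to 1.

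(2) Let $d$ be the number of variables of $w$. By (1), choose finite $p$-groups $Y_k$, for $k\ge1$, with $1-2^{-k}\delta<\Pr(Y_k,w)<1$. Let $S_k\subsetneq Y_k^d$ be the solution set of $w=1$.

The solution set in $(\prod Y_k)^d$ is $\prod S_k$. Its measure is $\prod\Pr(Y_k,w)>1-\delta$. A nonempty open set projects onto $Y_k^d$ for all but finitely many $k$, so it is not contained in $\prod S_k$. ∎

For $x^4$ the examples are completely explicit. By (2.1), in the group $A_i\ltimes H_i$ of Section 2, the proportion of elements with $x^4\ne1$ is exactly $2^{-i-1}$. For $i=1$ this is the dihedral group of order 16. (A remark after [2, Question 13.1] attributes a gap for $x^4$ to Laffey. As I recall it, Laffey's bound concerns groups that are not 2-groups. In any case, (2.1) shows that there is no gap among 2-groups.)

## 7. What remains open

The word $x^n$ is strongly concise if $n$ divides 6 [7], and it is not strongly concise if $n$ is not squarefree. This leaves the squarefree $n$ with a prime factor $p\ge5$. An analogue of Proposition 3.2 for $q=p$ would give nontrivial Hughes subgroups of unbounded index, and whether these exist is a long-standing open problem (see [1]).

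All our witnesses have infinitely many $w$-values. So they do not decide the question of Jaikin-Zapirain and Segal whether every word is concise in residually finite groups (see [3]). They do separate the two notions: $x^4$ is concise in all groups, as is every non-commutator word by a classical result of P. Hall, but it is not strongly concise.

## References

1. A. Abdollahi, M. Soleimani Malekan, *Profinite groups with many elements of bounded order*, Adv. Group Theory Appl. 13 (2022), 71–81.
2. G. Amir, G. Blachar, M. Gerasimova, G. Kozma, *Probabilistic laws on infinite groups*, arXiv:2304.09144.
3. C. Acciarri, P. Shumyatsky, *Varieties of groups and the problem on conciseness of words*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 27 (2026), 843–863.
4. R. M. Bryant, *Some infinitely based varieties of groups*, J. Austral. Math. Soc. 16 (1973).
5. C. Delizia, U. Jezernik, P. Moravec, C. Nicotera, *Gaps in probabilities of satisfying some commutator-like identities*, arXiv:1809.02997.
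6. E. Detomi, *A note on strong conciseness in virtually nilpotent profinite groups*, Arch. Math. 120 (2023).
7. E. Detomi, B. Klopsch, P. Shumyatsky, *Strong conciseness in profinite groups*, J. London Math. Soc. 102 (2020); arXiv:1907.01344.
8. E. Detomi, M. Morigi, P. Shumyatsky, *On conciseness of words in profinite groups*, J. Pure Appl. Algebra 220 (2016); arXiv:1507.03362.
9. J. D. Dixon, *Probabilistic group theory*, C. R. Math. Acad. Sci. Soc. R. Can. 24 (2002).
10. W. H. Gustafson, *What is the probability that two group elements commute?*, Amer. Math. Monthly 80 (1973), 1031–1034.
11. I. de las Heras, M. Pintonello, P. Shumyatsky, *Strong conciseness of coprime commutators in profinite groups*, arXiv:2303.08623.
12. I. de las Heras, A. Zozaya, *Strong conciseness and equationally Noetherian groups*, arXiv:2502.07427.
13. E. I. Khukhro, P. Shumyatsky, *Strong conciseness of Engel words in profinite groups*, Math. Nachr. 296 (2023), 2404–2416.
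14. Yu. G. Kleiman, *On a basis of the product of varieties of groups*, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).
15. Yu. G. Kleiman, *On identities in groups*, Trudy Moskov. Mat. Obshch. 44 (1982).
16. L. Lévai, L. Pyber, *Profinite groups with many commuting pairs or involutions*, Arch. Math. 75 (2000), 1–7.
17. P. Shumyatsky, *On profinite groups admitting a word with only few values*, arXiv:2401.15707.
18. M. R. Vaughan-Lee, *Uncountably many varieties of groups*, Bull. London Math. Soc. 2 (1970).
19. E. I. Zelmanov, *On periodic compact groups*, Israel J. Math. 77 (1992).
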